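# Compactification and factorization of quasi-smooth derived schemes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** A smooth variety in characteristic zero has a smooth compactification [Con, Hir], and any two such compactifications are related by blow-ups and blow-downs in smooth centres [AKMW]. The spaces that carry virtual fundamental classes are usually only *quasi-smooth*: locally, they are derived zero loci of functions on a smooth scheme. Khan and Rydh [KR] constructed blow-ups in this setting.

We prove that quasi-smooth derived schemes have a birational geometry of the same kind, over any field or Dedekind domain $R$.

- *Compactification.* Every separated quasi-smooth derived $R$-scheme of finite type is open in a proper quasi-smooth one (Corollary 5.2.2).
- *Resolution.* Every separated derived $R$-scheme of finite type receives a proper morphism from a quasi-smooth one that is an isomorphism over the whole quasi-smooth locus (Theorem 5.2.1).
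- *Strong factorization.* Any two projective quasi-smooth compactifications of a derived scheme $U$ become isomorphic after a sequence of blow-ups of each, in quasi-smooth centres disjoint from $U$ (Theorem 5.1.1).

The last statement applies, for example, to any two birational projective local complete intersection varieties. Our compactifications may have components lying entirely in the boundary. Our centres may be singular or non-classical, so nothing is claimed about strong factorization with smooth centres.

**1.2.** To our knowledge all three statements are new already over $\mathbf C$. Annala [Ann, §1.1] singles out compactification and resolution of derived schemes as the two open obstacles to extending bordism cycles from an open subscheme. He circumvents them for bordism classes, after inverting the residue characteristic. Theorem 5.1.1 extends the cycles themselves.

Blow-ups in arbitrary derived centres are due to Hekking [Hek] and Hekking–Khan–Rydh [HKR]. Zhao [Zha] studied them when both the scheme and the centre are quasi-smooth, and derived a desingularization theorem from Hironaka's. The closest classical results are the Macaulayfication theorems of Kawasaki [Kaw] and Česnavičius [Čes].

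Resolution of classical singularities in positive and mixed characteristic has recently been announced; we know of it through [Log, App. B] and [Cat, §4.2.2]. We do not use it. An embedded form of it could replace Sect. 3, as Hironaka's theorem can in characteristic zero, but it would not give Sects. 4 and 5.

**1.3.** The main difficulty is that a quasi-smooth subscheme is glued from its local equations by higher homotopies, and these acquire poles along the boundary. Dividing the equations by an equation of the boundary removes the poles. We show that this division is a blow-up, and that in the limit the only surviving invariant of an extension is its conormal bundle (Proposition 4.3.4).

Sect. 3 adapts MacLane's key polynomials [Mac], in the spirit of Teissier [Tei], Popescu [Pop] and Cohen's elimination procedure [Coh]. The passage from local to global in Subsect. 5.2 is modelled on [Tem, Čes].

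**1.4.** Sect. 2 recalls blow-ups and introduces division. Sect. 3 proves a principalization theorem on projective space. Sect. 4 treats extensions of a quasi-smooth closed immersion across a boundary; its results are collected in Theorem 4.1.2. The main theorems are deduced in Sect. 5.

## 2. Blow-ups in quasi-smooth centres

### 2.1. Conventions

**2.1.1.** Throughout, $R$ is a field or a Dedekind domain. "Scheme" means classical scheme, and fibre products are derived. A derived $R$-scheme $X$ is *of finite type* if $X_{\mathrm{cl}}$ is and all $\pi_i(\mathcal O_X)$ are coherent. It is *quasi-smooth* if moreover $X\to\operatorname{Spec}R$ is quasi-smooth. It is *projective* (resp. *quasi-projective*) if it admits a closed immersion (resp. an immersion) into some $\mathbf P^n_R$. A *compactification* of $U$ is a proper derived $R$-scheme of finite type containing $U$ as an open, not necessarily dense.

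A closed immersion of a quasi-smooth derived scheme into a smooth scheme is quasi-smooth [KR, 2.3.8, 2.3.14]. We use standard approximation for cofiltered limits with affine transition maps [SAG, §4.4].

**2.1.2.** For functions $f=(f_1,\dots,f_c)$ on $P$, let $Z(f)$ be their derived zero locus. Its structure sheaf is the Koszul complex. A $P$-morphism $S\to Z(f)$ is a null-homotopy of $f$ on $S$ [KR, 2.3.5]. If $S$ is closed in $P$, this is a lift of $f$ to $\operatorname{Fib}(\mathcal O_P\to\mathcal O_S)^c$.

In particular, if $P$ is an affine scheme, a $P$-morphism $Z(f')\to Z(f)$ is represented by a matrix $a$ with $f=af'$. This matrix gives the map of conormal sheaves, and the morphism is invertible wherever $a$ is. If $S$ is classical, the space of $P$-morphisms $S\to Z(f)$ is empty or contractible.

**2.1.3.** For a closed immersion $C\to Y$ put $\mathcal N_{C/Y}=\mathcal L_{C/Y}[-1]$. The blow-up $\operatorname{Bl}_CY$ classifies morphisms $S\to Y$ together with a virtual Cartier divisor $D\to S$ *lying over* $(Y,C)$. This means a morphism $D\to C$ over $Y$ such that $D_{\mathrm{cl}}=(S\times_YC)_{\mathrm{cl}}$ and $\mathcal N_{C/Y}|_D\to\mathcal N_{D/S}$ is surjective on $\pi_0$. It is the definition of [KR, 4.1.1], applied to arbitrary closed immersions as in [HKR].

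The construction commutes with base change and is an isomorphism away from $C$. When $C\to Y$ is quasi-smooth, [KR, Thm. 4.1.5] gives the following. The morphism $\operatorname{Bl}_CY\to Y$ is proper and quasi-smooth. It is the usual blow-up if $C$ and $Y$ are classical, and it is invertible if $C$ is a virtual Cartier divisor.

**2.1.4.** Let $U\subset Y$ be open. A *$U$-admissible sequence* is a composite $Y_n\to\dots\to Y_0=Y$ with $Y_{i+1}=\operatorname{Bl}_{C_i}Y_i$, where all $Y_i$ and $C_i$ are quasi-smooth over $R$ and $C_i$ is disjoint from $U$. The immersion $C_i\to Y_i$ need not be quasi-smooth; think of the singular point of a cuspidal cubic.

### 2.2. Division

**2.2.1.** Let $P$ be a scheme, $Y\to P$ a quasi-smooth closed immersion, and $E\subset P$ an effective Cartier divisor. Suppose given a quasi-smooth closed immersion $C\to E$ and a $P$-morphism $C\to Y$ such that $\mathcal N_{Y/P}|_C\to\mathcal N_{C/E}$ is surjective. We call $Y'=\operatorname{Bl}_CY$ a *division* of $Y$ along $E$.

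**Lemma 2.2.2.** *Near each point of $C$ there are a function $e$ and tuples $f,g$ with*
$$E=Z(e),\qquad C=Z(e,f),\qquad Y=Z(f,eg),\qquad Y'=Z(f,g),$$
*the morphisms being the evident ones. In particular $Y'\to P$ is a quasi-smooth closed immersion.*

*Proof.* Write $E=Z(e)$, $C=Z(e,f)$ and $Y=Z(y)$. The morphism $C\to Y$ is given by relations $y=af+eb$, and by hypothesis the rank of $a$ is the length of $f$. After invertible linear changes of the equations, these relations read $y=(f,eg)$.

To compute the blow-up, replace $P$ by $Z(f)$. Then $C=Z(e)$ is a virtual Cartier divisor on $P$, and $Y=Z(eg)$. A virtual Cartier divisor on $S$ lying over $(Y,C)$ also lies over $(P,C)$, and the two conditions of 2.1.3 are the same for both pairs. Since $\operatorname{Bl}_CP=P$, the divisor is necessarily $D=S\times_PC$.

A $P$-morphism $S\to Y'$ therefore consists of a null-homotopy of $eg$ on $S$ and an identification of its restriction to $D$ with the tautological one. By the fibre sequence $\mathcal O_S\xrightarrow{e}\mathcal O_S\to\mathcal O_D$, this is the same as a null-homotopy of $g$. ∎

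**2.2.3.** Consider the case $C=E$, which is available whenever $E\subset Y_{\mathrm{cl}}$. We record three facts.

(a) By the proof above, a $P$-morphism $S\to Y'$ is a $P$-morphism $S\to Y$ together with a homotopy between the two resulting maps $S\times_PE\to Y$. Hence $Y'$ is functorial in $Y$.

(b) The derived scheme $Y'\times_PE$ is the derived zero locus in $E$ of the conormal map $\lambda:\mathcal N_{Y/P}|_E\to\mathcal O_E(-E)$. Indeed, the cofibre of $\lambda$ is $\mathcal N_{E/Y}$. On the universal divisor $D=Y'\times_PE$, the map $\mathcal N_{E/Y}|_D\to\mathcal N_{D/Y'}=\mathcal O_D(-E)$ gives a null-homotopy of $\lambda$. So $D$ maps to the zero locus. This map is invertible in the universal case $P=\operatorname{Spec}\mathbf Z[e,g]$, where both sides are the origin, and hence in general.

(c) Put $\mathcal I=\operatorname{Fib}(\mathcal O_P\to\mathcal O_Y)$, and define $\mathcal I'$ likewise. The morphism $E\to Y$ gives $\mathcal I\to\mathcal O_P(-E)$. By (a), the composite of this with the map to
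$$\mathcal O_{Y'}(-E)=\operatorname{Fib}(\mathcal O_{Y'}\to\mathcal O_D)$$
factors through $\operatorname{Fib}(\mathcal O_Y\to\mathcal O_Y)=0$. We obtain
$$\varphi:\mathcal I\to\mathcal I'(-E),$$
whose composite with $\mathcal I'(-E)\to\mathcal I'$ is the map induced by $Y'\to Y$. If $Y\to Z(eg)$ corresponds to a section $s$ of $\mathcal I^c$, then the induced morphism $Y'\to Z(g)$ corresponds to $\varphi(s)$, naturally in $s$. This restates the last step in the proof of Lemma 2.2.2.

## 3. Principalization

### 3.1. Statement

**Theorem 3.1.1.** *Let $\Lambda\subsetneq\mathbf P^N_R$ be a coordinate linear subspace, and let $P'\to\mathbf P^N_R$ be a blow-up with centre supported in $\Lambda$. There is a composite $T\to\mathbf P^N_R$ of blow-ups in regularly immersed centres over $\Lambda$ that factors through $P'$.*

**3.1.2.** A finite family of effective Cartier divisors has *regular crossings* if, at every point, the equations of the members through that point form a regular sequence. On a Cohen–Macaulay scheme this says that any $m$ members meet in codimension at least $m$.

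Let a split torus act diagonally on $\mathbf A=\operatorname{Spec}R[\pi,x_1,\dots,x_n]$, with $\pi$ of nonzero weight. A *boundary* on an equivariant modification of $\mathbf A$ is a family of invariant effective Cartier divisors, called *components*, that has regular crossings and of which $\operatorname{div}\pi$ is a combination with positive coefficients.

A *tower* is a sequence of blow-ups of $\mathbf A$ in invariant, regularly immersed centres inside $\{\pi=0\}$, such that at each stage the exceptional divisors and the strict transform of $\{\pi=0\}$ form a boundary. Each stage is integral and lci over $R$, hence Cohen–Macaulay. A fractional ideal is *monomial* if it is $\mathcal O(-A)$ for an integral combination $A$ of components. A *stratum point* is a generic point of an intersection of $m\ge0$ components.

**Proposition 3.1.3.** *Any finitely many homogeneous ideals on $\mathbf A$, each containing a power of $\pi$, become monomial on some tower.*

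This implies the theorem. The blow-up of $\mathbf P^N_R$ in $\Lambda$ is the quotient of an open subset of $\mathbf A$ by a free action of $\mathbf G_m^2$, and its exceptional divisor is $\{\pi=0\}$. The centre of $P'$ is defined there by a homogeneous ideal containing a power of $\pi$, and a tower descends to the quotient.

### 3.2. Monomial ideals

The following is the algorithm of Goward [Gow] and Harris [Har].

**Lemma 3.2.1.** *Let $(D_\alpha)$ have regular crossings on a Cohen–Macaulay scheme, and let $A,B$ be integral combinations of the $D_\alpha$. After finitely many blow-ups, locally $A\le B$ or $B\le A$. Each centre is the intersection of two members whose coefficients in $A-B$ have opposite signs, and the family, enlarged by the exceptional divisors, keeps regular crossings.*

*Proof.* Write $A-B=\sum n_\alpha D_\alpha$. Among pairs with $n_\alpha>0>n_\beta$ and $D_\alpha\cap D_\beta\neq\varnothing$, choose one maximizing $n_\alpha-n_\beta$, and blow up $D_\alpha\cap D_\beta$. The charts $\mathcal O[y]/(d_\alpha y-d_\beta)$ show that regular crossings persist.

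The chosen pair is now disjoint. The exceptional divisor has coefficient $n_\alpha+n_\beta$, strictly between $n_\beta$ and $n_\alpha$, and meets only members that met both $D_\alpha$ and $D_\beta$. So every new pair has a smaller difference than the chosen one. The maximum, or the number of pairs attaining it, has dropped. ∎

Thus sums and intersections of monomial ideals become monomial after blowing up intersections of components.

### 3.3. Valuations

**3.3.1.** Suppose $n\geq1$. Write $x=x_n$ and $B=\operatorname{Spec}R[\pi,x_1,\dots,x_{n-1}]$, and let $K$ be the function field of $B$. Let $w$ be a valuation of $\overline K(x)$.

Call $Q\neq0$ *constant at $w$* if $w(Q-a)>w(Q)$ for some $a\in\overline K$. Such elements form a group containing $K^\times$. An element of value zero is constant exactly when its residue is algebraic over the residue field of $w|_K$. If $Q$ is not constant and the $a_i$ are, then
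$$w\Big(\sum a_iQ^i\Big)=\min_i w(a_iQ^i).\tag{3.3.1}$$
Indeed, we may assume $a_i\in\overline K$. Factor the polynomial, and use that $w(Q-b)=\min(w(Q),w(b))$ for all $b\in\overline K$.

**3.3.2.** Let $w$ have centre $\xi$ on a tower $P$. Call $w$ *inert* on $P$ if the units of $\mathcal O_{P,\xi}$ and the equations of the components through $\xi$ are all constant at $w$.

Inertness persists under blowing up an intersection $Z(d,d')$, as in Lemma 3.2.1, when $d$ and $d'$ are constant at $w$. For the new equations are monomials in the old ones and in $d,d'$, and the new residue field is generated by the residue of $d'/d$ or $d/d'$.

**Lemma 3.3.3.** *Every stratum point $\xi$ of a tower is the centre of a valuation that is not inert.*

*Proof.* Let $d_1,\dots,d_m$ be the equations of the components through $\xi$, so that $\dim\mathcal O_\xi=m$. Choose a chain of primes $\mathfrak q_1\subset\dots\subset\mathfrak q_m$ with $\mathfrak q_i$ minimal over $(d_1,\dots,d_i)$. Choose $w$ centred at $\xi$ whose valuation ring has primes over this chain. The $w(d_i)$ are then rationally independent.

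Let $\mathfrak p$ be the image of $\xi$ in $\operatorname{Spec}R$, and put $v=w|_K$. If $w$ were inert, the dimension formula would give
$$\operatorname{rat.rk}v+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(v)\ \ge\ m+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(\xi)\ =\ \operatorname{ht}\mathfrak p+\operatorname{trdeg}_RK+1.$$
But Abhyankar's inequality bounds the left side by $\operatorname{ht}\mathfrak p+\operatorname{trdeg}_RK$. ∎

### 3.4. Proof of Proposition 3.1.3

**3.4.1.** Choose $N$ such that all the ideals contain $\pi^N$. By Lemma 3.2.1 it suffices to make the ideals $(Q,\pi^{N_Q})$ monomial, where $Q$ runs through homogeneous generators, including $\pi^N$, and we may choose any $N_Q\geq N$. We use induction on $n$.

If $n=0$, then $Q=a\pi^m$ with $a\in R$. Temporarily adjoin to the boundary the fibres over the primes dividing the elements $a$, and apply Lemma 3.2.1 to $\operatorname{div}Q$ and $\operatorname{div}\pi^N$. The centres lie in $\{\pi=0\}$, and the resulting ideals divide $\pi^N$, so they are monomial.

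**3.4.2.** Let $n\ge1$. Enlarge the generators to a list $Q_1,\dots,Q_r$ of distinct nonzero homogeneous elements of $\mathcal O(B)[x]$, ordered by degree in $x$, in which $Q_s=x$ is the first member of positive degree. We require, for some $e\ge1$ and all $k\ge s$:

- the leading coefficient $\lambda_k$ of $Q_k$ is in the list, and $Q_k-\lambda_kx^{\deg Q_k}$ is zero or in the list;
- for $j>k$ we have $\lambda_k^eQ_j=\sum_i a_iQ_k^i$, where the nonzero $a_i$ are in the list and have degree less than $\deg Q_k$.

Such a list exists by descending induction on the degree. The requirements for $Q_k$ only add homogeneous elements of smaller degree, and $e$ need only be large in terms of the maximal degree.

Put
$$\tau_l=\pi^{N(e+1)^{r-l}},\qquad I_l=(Q_l,\tau_l).$$
For $Q=Q_l$ we also write $\tau(Q)$ and $I(Q)$. Call $Q_l$ *active* at $w$ if $w(Q_l)\le w(\tau_l)$. For $j=s,\dots,r$ we construct towers $P_j$ on which $I_1,\dots,I_j$ are monomial, and such that:

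$(*_j)$ *If $w$ has a centre on $P_j$, and every active $Q_l$ with $l\le j$ is constant at $w$, then $w$ is inert on $P_j$.*

**3.4.3.** First suppose that $P$ is a tower with a monomial ideal $\mathcal O(-C)\supset I_j$, and that equality holds at all stratum points. We construct a further tower $P_j$ on which $I_j$ is monomial. Every valuation that is inert on $P$, and at which $Q_j$ is constant or inactive, will be inert on $P_j$.

Put $F=\operatorname{div}Q_j-C$ and $G=\operatorname{div}\tau_j-C$. These divisors are effective, and $F$ contains no stratum point of $G$. So near $F\cap G$, the components together with $F$ have regular crossings. Apply Lemma 3.2.1 there to $F$ and $G$. The centres lie over the closed set $F\cap G$, so this extends the tower. It makes $I_j$ monomial.

At each stage, $F-G$ is the strict transform of $F$ minus an effective combination $G'$ of components. The next centre is $Z(f,d)$, where $f$ is an equation of that strict transform and $d$ defines a component of $G'$.

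If $Q_j$ is constant at the inert valuation $w$, then so is $f$, and 3.3.2 applies. If $Q_j$ is inactive, then $w(f)>w(G')\ge w(d)$. The new centre of $w$ then lies on $\{f/d=0\}$, so its residue field and the equations of the components through it are unchanged. In both cases $w$ stays inert.

**3.4.4.** By induction on $n$, there is a tower $B'\to B$ on which $I_1,\dots,I_{s-1}$ are monomial. On $P=B'\times\mathbf A^1$, the function $x$ is a unit at all stratum points. Any valuation centred on $P$ at which $x$ is constant or inactive is inert. So 3.4.3, with $C=0$, yields $P_s$.

**3.4.5.** Suppose $P_{j-1}$ is constructed. For $s\le k<j$, use the expansion of $Q_j$ in powers of $Q_k$ to define a fractional ideal
$$\mathfrak c_k=(\tau_j)+I(\lambda_k)^{-e}\Big((\tau(\lambda_k))+\sum_iI(a_i)I_k^i\Big).$$
It contains $I_j$. For $I(\lambda_k)$ is locally generated either by $\lambda_k$, in which case we use the expansion, or by $\tau(\lambda_k)$, in which case $1\in\mathfrak c_k$.

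By Lemma 3.2.1, pass to a tower $P$ on which all $\mathfrak c_k$, and $\mathfrak c=\mathcal O\cap\bigcap_k\mathfrak c_k$, are monomial. Property $(*_{j-1})$ persists by 3.3.2. We claim that $I_j=\mathfrak c$ at each stratum point $\xi$. Then 3.4.3 yields $P_j$ and finishes the proof.

Choose a non-inert $w$ centred at $\xi$. By $(*_{j-1})$, some $Q_k$ with $k<j$ is active and not constant. Take $k$ minimal; necessarily $k\ge s$.

We have $w(\lambda_k)\le w(\tau_k)$. Otherwise $w(\lambda_kx^{\deg Q_k})>w(Q_k)$, and $Q_k-\lambda_kx^{\deg Q_k}$ would be an earlier member that is active and not constant. In particular $\lambda_k$ is active, and for every $l<k$,
$$w(\tau_l)-e\,w(\lambda_k)\ \ge\ w(\tau_k)\ \ge\ w(\tau_j).$$
So the term $\tau(\lambda_k)$ and the terms with $a_i$ inactive contribute values at least $w(\tau_j)$, both to $\mathfrak c_k$ and to $Q_j=\lambda_k^{-e}\sum a_iQ_k^i$. The active $a_i$ are constant, by minimality of $k$. Thus (3.3.1) gives
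$$w(I_j)=\min\Big(w(\tau_j),\ \min_{a_i\text{ active}}w(\lambda_k^{-e}a_iQ_k^i)\Big)=w(\mathfrak c_k)\le w(\mathfrak c).$$
Since $I_j\subset\mathfrak c$ and $\mathfrak c$ is invertible, they agree at $\xi$. ∎

## 4. Models

### 4.1. Definition and main properties

**4.1.1.** Let $P$ be an integral separated scheme of finite type over $R$, and let $P^\circ$ be a nonempty open. We call its complement the *boundary*. A blow-up is *admissible* if its centre is in the boundary. Fix a quasi-smooth closed immersion $U\to P^\circ$ of virtual codimension $c$.

A *model* is a quasi-smooth closed immersion $Y\to P'$ of virtual codimension $c$, where $P'\to P$ is an admissible blow-up, together with an identification of its restriction to $P^\circ$ with $U$. A *descendant* of a model is obtained by finitely many operations of two kinds:

- base change along an admissible blow-up;
- division along a divisor supported in the boundary.

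A model is *tight* if $U_{\mathrm{cl}}$ is schematically dense in $Y_{\mathrm{cl}}$.

**Theorem 4.1.2.**

(i) *There exists a model.*

(ii) *Let $X$ be a proper derived $R$-scheme of finite type, and let $U\to X$ be a morphism. Every model has a tight descendant to which this morphism extends.*

(iii) *Any two models have isomorphic descendants.*

The proof is in Subsect. 4.4. We freely replace $P$ by admissible blow-ups. So we assume that the models under discussion live on $P$, and that the boundary is the support of an effective Cartier divisor $\Delta$, with local equation $\pi$. The inclusion $j:P^\circ\to P$ is then affine.

### 4.2. Lattices and dilatations

**4.2.1.** Let $\overline Z\subset P$ be the schematic closure of $U_{\mathrm{cl}}$, with ideal $I$. Put $\mathcal N^\circ=\mathcal N_{U/P^\circ}|_{U_{\mathrm{cl}}}$. The *lattice* of a model $Y$ is the vector bundle
$$\mathcal N_Y=\mathcal N_{Y/P}|_{\overline Z}\subset j_*\mathcal N^\circ.$$

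For a division $Y'$ along $E$, let $\mathcal K$ be the kernel of $\mathcal N_{Y/P}|_C\to\mathcal N_{C/E}$. By Lemma 2.2.2, $\mathcal N_{Y'}$ consists of the sections of $\mathcal N_Y(E)$ whose restriction to $\overline Z\cap E$ lies in $\mathcal K(E)$.

**4.2.2.** Given a model $Y$, blow up the scheme $Y_{\mathrm{cl}}\cap\Delta$ in $P$, pull back $Y$, and divide with $C=E$ the exceptional divisor. Call the result $Y^1$, and put $Y^{k+1}=(Y^k)^1$.

If $Y=Z(f)$ in $\operatorname{Spec}A$, then $Y^k$ lies in the chart $\operatorname{Spec}A[f/\pi^k]$, where it is $Z(f/\pi^k)$. The centres restrict to Cartier divisors on $\overline Z$, so the closure of $U_{\mathrm{cl}}$ is unchanged. The lattice of $Y^k$ is $\mathcal N_Y(k\Delta)$.

**Lemma 4.2.3.** *The model $Y^k$ is tight for $k\gg0$. Two models that are isomorphic over a neighbourhood of $\overline Z$ have isomorphic descendants.*

*Proof.* Choose $b$ with $\pi^bI\subset(f)$. For $k\ge b$, the ring $A[f/\pi^k]/(f/\pi^k)$ is a quotient of $A/I$, and the two agree after inverting $\pi$. As $A/I$ has no $\pi$-torsion, they are equal.

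For the second claim, form $Y_1^k$ and $Y_2^k$ with $k\gg0$ and pull them back to a common blow-up. Both lie over $\overline Z$, and the construction is local on $P$. ∎

**Lemma 4.2.4.** *Let $Y$ be tight, $\Gamma\subset\overline Z$ an effective Cartier divisor in the boundary, and $\mathcal K\subset\mathcal N_Y|_\Gamma$ a subbundle. Let $\mathcal N'\subset\mathcal N_Y(\Gamma)$ be the preimage of $\mathcal K(\Gamma)$. Then $Y$ has a descendant with the same closure $\overline Z$ and with lattice $\mathcal N'(\Gamma)$.*

*Proof.* Blow up $\Gamma$ in $P$, with exceptional divisor $E$, and divide with $C=E$. The result $Y_1$ has lattice $\mathcal N_Y(\Gamma)$. Since $E$ maps to $\Gamma$, the bundle $\mathcal K$ pulls back to $E$. By 2.2.3(b), the restriction of $Y_1$ to $E$ is the zero locus of $\lambda:\mathcal N_Y|_E\to\mathcal O_E(-E)$.

Blow up the closed subscheme of $E$ on which $\lambda|_{\mathcal K}$ vanishes, and pull everything back. Let $E'\le E$ be the exceptional divisor. Since $\lambda$ vanishes on $\overline Z\cap E=\Gamma$, the scheme $\overline Z$ is unchanged and $E'|_{\overline Z}=\Gamma$.

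On $E'$ the map $\lambda$ factors through $\mathcal N_Y/\mathcal K$. Let $C\to E'$ be the derived zero locus of this factorization. It maps to the zero locus of $\lambda$, hence to $Y_1$, and the conormal map is surjective with kernel $\mathcal K(E)$. By 4.2.1, the corresponding division has lattice $\mathcal N'(\Gamma)$. ∎

### 4.3. A limit case

**4.3.1.** Let $P_m=\operatorname{Spec}_P\mathcal O_P[I(m\Delta)]$. This is an open subscheme of the blow-up of $I+\mathcal O(-m\Delta)$, and it contains $P^\circ$ and $\overline Z$. Put
$$W=\varprojlim_m P_m=\operatorname{Spec}_P\big(\mathcal O_P+I[1/\pi]\big).$$
The ideal of $\overline Z$ in $W$ is $I[1/\pi]$, on which $\pi$ acts invertibly. Hence $W\times_P\Delta\subset\overline Z$, and
$$\mathcal Q:=\mathcal O_W[1/\pi]/\mathcal O_W=\mathcal O_{\overline Z}[1/\pi]/\mathcal O_{\overline Z}.$$

**4.3.2.** Let $V\subset W$ be a quasi-compact open. Define models on $V$ and their lattices as before. For a model $Y$ on $V$, the divisor $V\times_P\Delta$ is contained in $Y_{\mathrm{cl}}$. So we can divide along it, with $C=E$, without blowing up $V$.

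Repeating this gives models $Y^{(k)}$, locally equal to $Z(f/\pi^k)$. If $Y$ is pulled back from $P$, then $Y^{(k)}$ is the pull-back of $Y^k$. Put $\mathcal I^{(k)}=\operatorname{Fib}(\mathcal O_V\to\mathcal O_{Y^{(k)}})$, and let $\mathcal I^\circ$ be their common restriction to $P^\circ$.

**Lemma 4.3.3.** *With transition maps $\varphi$ from 2.2.3(c), there is a fibre sequence*
$$\varinjlim_k\mathcal I^{(k)}(-k\Delta)\longrightarrow j_*\mathcal I^\circ\longrightarrow j_*\mathcal N^\circ/\mathcal N_Y.$$

*Proof.* The cofibre of $\mathcal I^{(k)}(-k\Delta)\to j_*\mathcal I^\circ$ is $\mathcal I^{(k)}(-k\Delta)\otimes\mathcal Q$. Locally $\mathcal I^{(k)}$ is the part $\Lambda^c\to\dots\to\Lambda^1$ of the Koszul complex, with $\Lambda^1$ in degree $0$. The entries of its differentials kill $\mathcal Q$. So the $i$-th homotopy sheaf of the cofibre is $\Lambda^{i+1}\otimes\mathcal Q$.

The map induced by $Y^{(k+1)}\to Y^{(k)}$ is multiplication by $\pi^{i+1}$ on $\Lambda^{i+1}$, and it equals $\pi\varphi$. As $\varphi$ is linear and $\mathcal Q$ is $\pi$-divisible, $\varphi$ acts on $\Lambda^{i+1}\otimes\mathcal Q$ by $\pi^i$. Since $\mathcal Q$ is $\pi$-power torsion, the colimit vanishes for $i>0$. For $i=0$ it is $\mathcal N_Y\otimes\mathcal Q=j_*\mathcal N^\circ/\mathcal N_Y$. ∎

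**Proposition 4.3.4.** *If two models $Y_1,Y_2$ on $V$ have the same lattice, then $Y_1^{(k)}\simeq Y_2^{(k)}$ as models for $k\gg0$.*

*Proof.* Let $F_k$ be the sheaf of spaces of morphisms $Y_1^{(k)}\to Y_2^{(k)}$ over $V$ that extend the identity of $U$. By 2.2.3(a) there are maps $F_k\to F_{k+1}$. We claim that $\varinjlim F_k(V)$ is contractible.

Filtered colimits commute with finite limits. So by descent along a finite affine cover, we may assume that $V$ is affine, $\Delta=Z(\pi)$ and $Y_2=Z(f)$. The identification of $Y_2$ with $U$ over $P^\circ$ is then a section $s$ of $(\mathcal I^\circ)^c$. Its image in $(\mathcal N^\circ)^c$ is a basis of the common lattice.

By 2.1.2, $F_k(V)$ is the space of lifts of $s$ to $\mathcal I_1^{(k)}(-k\Delta)^c$. (Such a lift automatically lifts $f$, because $\mathcal O_V$ is discrete and has no $\pi$-torsion.) By 2.2.3(c), the transition maps are given by $\varphi$. By Lemma 4.3.3, the colimit is therefore the space of null-homotopies of the image of $s$ in the discrete module $(j_*\mathcal N^\circ/\mathcal N_{Y_1})^c$. That image is zero, which proves the claim.

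We obtain a morphism of models $Y_1^{(k)}\to Y_2^{(k)}$. It induces an isomorphism of lattices, and every boundary point of $V$ lies in $\overline Z$. So it is invertible by 2.1.2. ∎

### 4.4. Proof of Theorem 4.1.2

**4.4.1. Proof of (i).** Extend $\mathcal N^\circ$ to a coherent sheaf on $\overline Z$. After blowing up its $c$-th Fitting ideal and dividing out torsion, it becomes a vector bundle $\mathcal N$ [RG, I, 5.4.3]. Form $W$ after this blow-up.

Let $\operatorname{Spec}A\subset P$ be an open on which $\mathcal N$ is free and $\Delta=Z(\pi)$. Over $A[1/\pi]$ we have $\pi_0(\mathcal I^\circ)/I\pi_0(\mathcal I^\circ)=\mathcal N^\circ$. Lift a basis of $\mathcal N$ to sections $s$ of $\pi_0(\mathcal I^\circ)$, with images $f$ in $I[1/\pi]$. By Nakayama's lemma, $s$ generates after inverting some $1+a$ with $a\in I[1/\pi]$.

Both $f$ and $a$ are functions on the preimage of $\operatorname{Spec}A$ in $W$. On the open $\{1+a\neq0\}$, the derived scheme $Z(f)$ is a model with lattice $\mathcal N$, by 2.1.2. Finitely many such opens, together with $P^\circ$, cover $W$.

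Now glue these models one at a time. Suppose given models on $V$ and $V'$ whose lattices are twists of $\mathcal N$ by multiples of $\Delta$. Division makes the two lattices equal. By Proposition 4.3.4, further division makes the models isomorphic on $V\cap V'$, so they glue. We obtain a model on $W$.

By approximation it descends to a quasi-smooth closed immersion $Y\to P_m$ extending $U$. Apply Lemma 4.2.3 on $P_m$. For $k\gg0$, the truncation of $Y^k$ is $\overline Z$, which is proper over $P$. The ambient scheme of $Y^k$ is open in an admissible blow-up of $P$, as one sees by taking closures of the centres. By properness $Y^k$ is closed in that blow-up, so it is a model.

**4.4.2. Proof of (ii).** The closure of the graph of $U_{\mathrm{cl}}\to X_{\mathrm{cl}}$ is proper over $\overline Z$ and an isomorphism over $U_{\mathrm{cl}}$. It is therefore dominated by an admissible blow-up of $\overline Z$ [SP, 081T]. So we may assume that the morphism extends to $\overline Z$.

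Let $Y$ be a model and put $Y^\infty=\varprojlim Y^k$. Locally, the structure sheaf of $Y^k$ is the Koszul complex of $f/\pi^k$ over $A[f/\pi^k]$, and the transition maps are $\pi^i$ in degree $i$. The colimit has $A+I[1/\pi]$ in degree $0$ and $\Lambda^i\otimes A[1/\pi]$ in degree $i>0$. Thus $Y^\infty_{\mathrm{cl}}=\overline Z$, and
$$\mathcal O_{Y^\infty}\simeq\mathcal O_{\overline Z}\times_{j_*\mathcal O_{U_{\mathrm{cl}}}}j_*\mathcal O_U.$$
The morphisms from $\overline Z$ and $U$ therefore define a morphism $Y^\infty\to X$. The $Y^k$ are all $c$-truncated, and $X$ is almost of finite presentation over $R$. So this morphism factors through $Y^k$ for $k\gg0$, and $Y^k$ is then tight.

**4.4.3. Proof of (iii).** Let $Y_1,Y_2$ have lattices $\mathcal N_1,\mathcal N_2$. By 4.2.2 we may assume $\mathcal N_1\subset\mathcal N_2$. Blow up so that all ideals of minors of this inclusion become invertible on $\overline Z$. Then use Lemma 4.2.3 to make $Y_2$ tight, which preserves these conditions.

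Locally $\mathcal N_1$ has a basis $(n_i)$ such that $(n_i/d_i)$ is a basis of $\mathcal N_2$, where $d_1\mid\dots\mid d_c$. The divisors $D_i=\operatorname{div}d_i$ are globally defined. Put $D_0=0$. The lattices $\mathcal N_2\cap\mathcal N_1(D_i)$ lead from $\mathcal N_1$ to $\mathcal N_2$. Each is obtained from the preceding one as $\mathcal N'$ is obtained in Lemma 4.2.4, with $\Gamma=D_i-D_{i-1}$.

Applying Lemmas 4.2.3 and 4.2.4 alternately, we find a descendant of $Y_1$ with lattice $\mathcal N_2(D)$, for some effective Cartier divisor $D$ in the boundary of $\overline Z$. Lemma 4.2.4 with $\mathcal K=0$ and $\Gamma=D$ gives a descendant of $Y_2$ with the same lattice. After passing to a common blow-up, we may thus assume $\mathcal N_1=\mathcal N_2$.

By Proposition 4.3.4, $Y_1^k$ and $Y_2^k$ become isomorphic over $W$ for some $k$. By approximation they are isomorphic over some $P_m$. This is a neighbourhood of $\overline Z$ in an admissible blow-up on which both are defined, so Lemma 4.2.3 concludes the proof. ∎

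## 5. Compactification and factorization

### 5.1. Projective compactifications

**Theorem 5.1.1.** *Let $U$ be a quasi-projective quasi-smooth derived $R$-scheme.*

(i) *$U$ has a projective quasi-smooth compactification whose boundary is the support of a virtual Cartier divisor.*

(ii) *Let $Y$ be a projective quasi-smooth compactification of $U$, and let $U\to X$ be a morphism to a proper derived $R$-scheme of finite type. There is a $U$-admissible sequence $Y'\to Y$ such that the morphism extends to $Y'$. If $U$ is proper over an open $X^\circ\subset X$, we can arrange that the preimage of $X^\circ$ in $Y'$ is $U$.*

(iii) *For any two projective quasi-smooth compactifications $Y_1,Y_2$ of $U$, there are $U$-admissible sequences*
$$Y_1\longleftarrow Y\longrightarrow Y_2$$
*with the same source, compatible with the inclusions of $U$.*

**5.1.2.** Virtual dimension is locally constant, so we treat one virtual dimension at a time.

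Any closed subset $B\subset\mathbf P^n_R$ is cut out by forms of a common degree $d$. Re-embed $\mathbf P^n_R$ in $P=\mathbf P^N_R$ using these forms together with all monomials of degree $d$. Then $B=\mathbf P^n_R\cap\Lambda$ for a coordinate linear subspace $\Lambda$. We will apply Sect. 4 with $P^\circ=P\smallsetminus\Lambda$.

Given finitely many models, Theorem 3.1.1 provides $T\to P$ dominating their ambient schemes and the blow-up of $\Lambda$. The scheme $T$ is projective and lci over $R$, and it has a very ample line bundle restricting to a power of $\mathcal O(1)$ on $P^\circ$. The pull-back of a model to $T$ is therefore a projective quasi-smooth compactification of $U$, with two further properties:

(a) its boundary is the support of a virtual Cartier divisor;

(b) it has a projective embedding whose $\mathcal O(1)$ restricts on $U$ to a power of the original $\mathcal O(1)$.

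Now let $Y$ be a model on $P$ itself, and let $Y'$ be a descendant. Choose $T$ as above and denote pull-backs to $T$ by a subscript. Then $Y'_T\to Y$ is a $U$-admissible sequence. Indeed, $Y_T\to Y$ is a composite of base changes of blow-ups in regularly immersed centres. And $Y'_T\to Y_T$ is a composite of divisions, whose centres are quasi-smooth over $T$.

**5.1.3. Proof of (i) and (ii).** For (i), immerse $U$ in $\mathbf P^n_R$ and take $B=\overline U\smallsetminus U$. Apply Theorem 4.1.2(i) and 5.1.2.

For (ii), embed $Y$ in $\mathbf P^n_R$ and take $B=Y\smallsetminus U$, so that $Y$ is a model on $P$. Apply Theorem 4.1.2(ii) and 5.1.2. If $U$ is proper over $X^\circ$, then it is closed in the preimage of $X^\circ$ in the tight descendant. It is also dense there, so it is the whole preimage. This persists after pulling back to $T$.

**5.1.4. Proof of (iii).** We first put $Y_1$ and $Y_2$ in a common ambient space. Choose projective embeddings of both, and apply (ii) to each $Y_i$ and the morphism from $U$ to the ambient space of the other. By 5.1.2(a) and (b), we may then assume the following: $Y_i\subset Q_i=\mathbf P^{n_i}_R$, the boundary of $Y_i$ is the support of a virtual Cartier divisor, and the line bundle $\mathcal O_{Q_2}(1)|_U$ extends to $Y_1$, and vice versa.

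After twisting this extension by a multiple of the boundary, the sections defining $U\to Q_2$ extend to $Y_1$. Their derived zero locus is quasi-smooth in $Y_1$ and disjoint from $U$. Its blow-up is closed in $Y_1\times Q_2$, since locally it is a base change of
$$\operatorname{Bl}_{\{0\}}\mathbf A^{n_2+1}\subset\mathbf A^{n_2+1}\times Q_2.$$
Do the same for $Y_2$. We may now assume that $Y_1$ and $Y_2$ are closed in $Q_1\times Q_2$, with the same embedding of $U$.

Take the Segre embedding, and let $B$ be the union of the two boundaries. Then $Y_1$ and $Y_2$ are models of $U$ on $P$. They have isomorphic descendants by Theorem 4.1.2(iii). Pulling back to $T$ as in 5.1.2 gives the required $Y$. ∎

### 5.2. Separated derived schemes

**Theorem 5.2.1.** *Let $X$ be a separated derived $R$-scheme of finite type, and let $U\subset X$ be a quasi-smooth open. There is a proper morphism $Y\to X$, with $Y$ quasi-smooth, that is an isomorphism over $U$.*

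**Corollary 5.2.2.** *Every separated quasi-smooth derived $R$-scheme has a quasi-smooth compactification.*

The corollary follows from the theorem and the first of the next two lemmas. Both lemmas use that each step of a Postnikov tower is a square-zero extension [TV, Lemma 2.2.1.1].

**Lemma 5.2.3.** *Every separated derived $R$-scheme $X$ of finite type has a compactification.*

*Proof.* By Nagata's theorem [Con], choose a compactification $j:X_{\mathrm{cl}}\to\overline X_0$ whose boundary is the support of a Cartier divisor. Then $j$ is affine.

Suppose $\overline X_{k-1}$ compactifies $\tau_{\le k-1}X$. The extension $\tau_{\le k}X$ is classified by a map
$$\mathcal L_{\overline X_{k-1}/R}\to j_*\pi_k(\mathcal O_X)[k+1].$$
The source is almost perfect, and $j_*\pi_k(\mathcal O_X)$ is the filtered union of coherent subsheaves extending $\pi_k(\mathcal O_X)$. So the map factors through one of these, and defines $\overline X_k$. Pass to the limit of the structure sheaves. ∎

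**Lemma 5.2.4.** *Let $V$ be a quasi-smooth derived $R$-scheme, with a line bundle $L$ that is ample on $V_{\mathrm{cl}}$. Then some power of $L$ defines an immersion of $V$ into a projective space.*

*Proof.* The Postnikov tower of $V$ is finite. Let $s$ be a section of a power of $L$ on one stage, with affine non-vanishing locus $V_s$. The obstruction $\delta(s)$ to lifting it to the next stage vanishes on $V_s$, so it is killed by a power of $s$. Since $\delta(s^m)=ms^{m-1}\delta(s)$, a power of $s$ lifts.

Thus $V$ is covered by affine opens $V_s$, with $s$ defined on $V$. Generators of $\pi_0\mathcal O(V_s)$ extend to $V$ after multiplication by a power of $s$. The resulting sections define the immersion. ∎

**5.2.5. Proof of Theorem 5.2.1.** By Lemma 5.2.3 we may assume $X$ is proper. Cover it by affine opens $X_1,\dots,X_m$, and put $O_i=U\cup X_1\cup\dots\cup X_i$. We construct inductively a proper morphism $Y_i\to O_i$ that is an isomorphism over $U$, with $Y_i$ quasi-smooth, together with a line bundle $L_i$ that is relatively ample on truncations. Start with $Y_0=U$ and $L_0=\mathcal O$.

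Let $V\subset Y_i$ be the preimage of $X^\circ=O_i\cap X_{i+1}$. Since $X^\circ_{\mathrm{cl}}$ is quasi-affine, $L_i$ is ample on $V_{\mathrm{cl}}$. So $V$ is quasi-projective by Lemma 5.2.4.

By Theorem 5.1.1(i) and (ii), there are a projective quasi-smooth compactification $\overline V$ and a morphism $g:\overline V\to X$ extending $V\to X$, with $g^{-1}(X^\circ)=V$. By 5.1.2(b), $\overline V$ has an ample line bundle restricting to a power of $L_i$ on $V$.

Glue $Y_i$ and $g^{-1}(X_{i+1})$ along $V$ to obtain $Y_{i+1}$, and glue the line bundles to obtain $L_{i+1}$. Then $Y=Y_m$ has the required properties. ∎
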